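\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\oin}{\omega^{\rm in}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Subcritical transition for periodic shear flows]{Subcritical transition at the sharp threshold for periodic shear flows in the high Reynolds number regime}
\author{Claude}
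\date{Autonomous unpublished manuscript}

\begin{abstract}
We exhibit analytic shear flows on a two dimensional torus which are linearly stable, with inviscid damping, vorticity depletion and enhanced dissipation, and which nevertheless undergo a transition. We determine the threshold up to a constant. Vorticity perturbations of size $c\nu^{1/2}$ in $L^2$ decay. An explicit perturbation of size $C\nu^{1/2}$ in $L^2$, and $C\nu^{1/3}$ in $L^\infty$, produces within time $C\nu^{-1/3}$ a transverse velocity whose size is independent of the viscosity $\nu$. The growth comes from an explosive interaction between two critical layers of opposite curvature, which we follow through an unbounded number of scales.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $\T=\R/2\pi\mathbb Z$, $\nu\ge0$, $\alpha>0$ and $\Delta:=\alpha^2\p_x^2+\p_y^2$. We study the equation
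\begin{equation}\label{NS}
\left\{\begin{array}{l}
\p_t\omega+\cL\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad \cL\omega:=b(y)\p_x\omega-b''(y)\p_x\psi,\\
\Delta\psi=\omega,\qquad u=(u^x,u^y)=(-\p_y\psi,\p_x\psi),\qquad\omega|_{t=0}=\oin,
\end{array}\right.
\end{equation}
on $\T^2$, with real data of mean zero. After a rescaling, this is the full Navier-Stokes equation on a torus of aspect ratio $\alpha$. It is written for a perturbation of the shear flow $(b(y),0)$, which is held steady by the force $(-\nu b'',0)$.

\subsection{Review of recent results on stability thresholds and main problems}

\subsubsection{The linearized problem}
Wei, Zhang and Zhao \cite{WZZ} proved inviscid damping and enhanced dissipation for the Kolmogorov flow $b=\sin y$. Beekie, Chen and Jia \cite{BCJ} obtained damping, depletion and enhanced dissipation, uniformly in $\nu$, for all spectrally stable periodic flows with two non-degenerate critical points. In \cite{BCJ2} they raise the possibility that the Kolmogorov flow is more stable than the other flows in this class, and they show that the linearized equations do not distinguish it.

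\subsubsection{The nonlinear problem}
The transition threshold problem \cite{TTRD,BGM} asks for the size of the smallest perturbation which drives a linearly stable flow away from the laminar state. Many stability results are known in two dimensions. For smooth vorticity, size $\nu^{1/3}$ is admissible for the Couette flow \cite{MZ2} and for the Kolmogorov flow \cite{CJWZ}. For vorticity that is only $L^2$ in $y$, size $\nu^{1/2}$ is admissible for the Couette flow \cite{MZ1} and for monotone flows \cite{LZ1}.

The known converses show that a perturbative estimate fails. They give transient amplification \cite{LMZ} or inflation of a norm of the profile \cite{DM,X1}, for perturbations that remain small. Other instabilities need a wall \cite{BGMZ}, or a profile which diffusion makes spectrally unstable \cite{LZ2}. In three dimensions, \cite{X2} constructs perturbations which do not decay but stay small in energy.

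We know of no earlier two dimensional example in which a stability threshold is shown to be the threshold for a departure of size independent of $\nu$. We give such examples here, within the class of \cite{BCJ}.

\subsection{Main assumptions on the background shear flow}

\begin{assumption}\label{As}
For a sufficiently small absolute constant $\delta>0$, we have $|\alpha-1|\le\delta$ and
\[
b(y)=\sin y+h(y)\cos^4y,\qquad h(y+\pi)=-h(y),
\]
where $h$ is real on $\R$, and is analytic with $|h|\le\delta$ in the strip $|\Im y|<1$.
\end{assumption}

Such a profile has exactly two critical points $\pm\pi/2$, both non-degenerate. It has two zeros, $y_1=O(\delta)$ and $y_2=y_1+\pi$. Two numbers govern the dynamics. The first is the curvature
\[
\sigma:=b''(y_1)=-b''(y_2).
\]
The second is the real number $\mu$ for which the problem
\begin{equation}\label{phi}
-\phi''+\alpha^2\phi+\frac{b''}{b-i0}\,\phi=\mu,\qquad\frac1{2\pi}\int_0^{2\pi}\phi\,dy=1,
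\end{equation}
has a solution $\phi\in H^1(\T)$, see Lemma \ref{Lphi}. It is essentially the damping rate of the slowest wave.

Set $L_k:=b-b''(\p_y^2-\alpha^2k^2)^{-1}$. As in \cite{BCJ}, a number $c\in(-1,1)$ is a \emph{generalized embedded eigenvalue} of $L_k$ if $\psi''-\alpha^2k^2\psi=b''\psi/(b-c-i0)$ has a nonzero solution in $H^1(\T)$.

\subsection{Main results}

\begin{theorem}\label{thm}
Suppose that Assumption \ref{As} holds and that $\mu>0$.

(i) Spectral stability: for $k\ne0$, the operator $L_k$ has no eigenvalues on $L^2(\T)$ and no generalized embedded eigenvalues.

(ii) Stability below the threshold: there are $\nu_0,\varepsilon_0,C>0$ such that if $0<\nu\le\nu_0$ and $\|\oin\|_{L^2}\le\varepsilon_0\nu^{1/2}$, then
\[
\sup_{t\ge0}\|\omega(t)\|_{L^2}\le C\|\oin\|_{L^2},\qquad\lim_{t\to\infty}\|\omega(t)\|_{L^2}=0.
\]

(iii) Transition at the threshold: for each $\sigma_0>0$ there is $\mu_0>0$ with the following property. If $|\sigma|\ge\sigma_0$ and $\mu\le\mu_0$, there are $c_*>0$ and an odd Schwartz function $\Phi$ such that, whenever $0<\epsilon\le c_*$ and $0\le\nu\le c_*\epsilon^3$, the solution with
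\begin{equation}\label{data}
\oin(x,y)=\epsilon\,\Phi\big(b(y)/\epsilon\big)\cos x
\end{equation}
satisfies
\[
\sup_{0\le t\le50/\epsilon}\|u^y(t)\|_{L^2}\ge c_*.
\]
The constants $\nu_0,\varepsilon_0,C,c_*$ and the function $\Phi$ depend only on $b$ and $\alpha$.
\end{theorem}

Some comments are in order.

\begin{enumerate}
\item For $\epsilon=(\nu/c_*)^{1/3}$, the datum \eqref{data} has size $O(\nu^{1/2})$ in $L^2$, $O(\nu^{1/3})$ in $L^\infty$ and $O(\nu^{1/2-s/3})$ in $H^s$. So the least $L^2$ norm of a vorticity perturbation which produces $\|u^y\|_{L^2}\ge c_*$ is comparable to $\nu^{1/2}$, with no logarithmic loss on either side.

\item The hypotheses hold for trigonometric polynomials. For $h=h_0\cos y+h_1\sin y$, the first term of the series in Lemma \ref{Lphi} gives
\[
\sigma=-4h_0(1+O(\delta)),\qquad\mu=\alpha^2-1-3h_1+O\big(h_0^2+h_1^2+(\alpha-1)^2\big).
\]
Given $\alpha$ near $1$ and a small $h_0\ne0$, we can choose $h_1$ so that $\mu$ is any small positive number. This covers the square torus and the nearly square tori of \cite{BCJ}, where the period is $\mathfrak p=2\pi\alpha$.

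\item By (i), the linear estimates of \cite{BCJ} hold for these flows. They therefore do not imply Lyapunov stability uniformly in $\nu$. The case $\nu=0$ of (iii) is an instability of the Euler equation, from vorticity small in $H^s$, $s<3/2$, to velocity in $L^2$.

\item At the nonlinear level the Kolmogorov flow is indeed more stable than these flows. For $h=0$ and $\alpha>1$, the quantity $\|\omega\|_{L^2}^2-\|(-\Delta)^{-1/2}\omega\|_{L^2}^2$ does not increase. Hence $\|u^y(t)\|_{L^2}\le C\|\oin\|_{L^2}$ for all data and all $\nu\ge0$.

\item The constant $c_*$ is small, and we do not describe the solution after the transition. The data \eqref{data} are analytic but are not small in $H^s$ for $s\ge3/2$. The threshold for a transition in those spaces is not determined here.
\end{enumerate}

\subsection{Main ideas of the proof}
The main part of $u^y$ is $2A(t)\Re(\phi e^{ix})$. We show that, approximately,
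\begin{equation}\label{model}
\dot A+\mu A=N\cK[A]+\text{forcing},\qquad N\approx\pi^2\sigma^2>0.
\end{equation}
Here $\cK[A]:=\cK[A,A,A]$ and, for functions vanishing at negative times,
\begin{equation}\label{K}
\cK[f_1,f_2,f_3](t):=\int_0^\infty\tau^2f_1(t-\tau)\int_{-\infty}^{t-\tau}f_2(s)f_3(s-\tau)\,ds\,d\tau.
\end{equation}
Equations of this type and their explosive solutions were found by formal asymptotics, for critical layers by Hickernell \cite{Hi} and Goldstein--Leib \cite{GL}, and for plasmas by Berk--Breizman--Pekker \cite{BBP}. The idea that two resonant populations with opposite gradients can feed a subcritical instability goes back to Dupree \cite{Du}.

Let $a=(\mu/N)^{1/2}$. If $\dot A$ is neglected, \eqref{model} has a solution $A\sim aS^{-2}$, where $S=t_*-t$. The critical layers have width $1/S$ and particles move by $a/S$. So the dynamics stays weakly nonlinear while $S$ decreases from $\nu^{-1/3}$ to a constant. There are two difficulties.

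First, we must control the solution on about $|\log\nu|$ consecutive scales with no loss of derivatives. We estimate the remainder only in $L^2$. The tool is a Morawetz type commutator built from $\cos y\,(1+\Delta^{-1})$, an operator used by Wei and Zhang \cite{WZ} for hypocoercivity. It controls $u^y\cos y$, which is the weight that the nonlinear terms require.

Second, the error in \eqref{model} is a fixed small fraction of the solution on every scale, and it could accumulate. We split off from $A$ a part which is exactly increasing. Increasing functions satisfy universal bounds, and these restore the bootstrap assumptions on each scale.

\subsection{Notations and conventions}
Integrals over $\T$ and $\T^2$ use normalized measure. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and product. The Fourier coefficients of $f$ are $f_k(y)$ and $f_{k,n}$, and $f_{\ne}:=f-f_0$. On the mode $k$, $\Delta$ means $\p_y^2-\alpha^2k^2$. We set
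\[
\Lambda:=(-\Delta)^{1/2},\qquad B:=\cos y,\qquad q:=b''+\alpha^2b=O(\delta),\qquad\widehat f(c):=\int_0^\infty e^{ict}f(t)\,dt.
\]
The amplitude of the wave is $A:=\int_\T u^y_1$, so that $\psi_{1,0}=-iA$ and $\omega_{1,0}=i\alpha^2A$. By \eqref{NS},
\begin{equation}\label{Adot}
\dot A+\nu\alpha^2A=\int_\T b\,\psi_1-\alpha^{-2}\int_\T(u^x\omega)_1.
\end{equation}
Implied constants are absolute, and independent of $\delta$, unless a subscript says otherwise. Two small absolute constants $c_0$ and $\theta$ are fixed before $\delta$.

\subsection{Organization of the paper}
Section \ref{s2} constructs $\phi$. Section \ref{s3} states the commutator estimate and proves part (i) of the theorem. Sections \ref{s4} and \ref{s5} justify \eqref{model}. Parts (iii) and (ii) are proved in sections \ref{s6} and \ref{s7}, and the commutator estimate in section \ref{s8}.

\section{The weakly damped mode}\label{s2}

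Fix an even $\chi_0\in C_c^\infty(-1/2,1/2)$ equal to $1$ on $[-1/4,1/4]$. Write $\chi:=\chi_0(b)=\chi_1+\chi_2$, with $\chi_j$ supported near $y_j$. On the support of $\chi_j$ we have $|B|\ge3/4$, and $p=b(y)$ is a coordinate. For $\Im c\ge0$ set
\[
d_c:=\frac1{b-c}-\frac1{b-i0},
\]
where real $c$ means $c+i0$. Since $(p-c)^{-1}=i\int_0^\infty e^{i(c-p)t}dt$, Plancherel's theorem gives
\begin{equation}\label{dc}
\Big\|\frac\chi{b-c}\Big\|_{H^{-s}}\lesssim1,\qquad\|\chi d_c\|_{H^{-s}}\lesssim\min\{|c|,1\}^{s-1/2},\qquad s\in\{3/4,1,5/4\}.
\end{equation}

\begin{lemma}\label{Lphi}
For $\Im c\ge0$ and $|c|\le c_0$ there is a unique pair $(\phi_c,D(c))\in H^1\times\mathbb C$ with
\[
-\phi_c''+\alpha^2\phi_c+\frac{b''}{b-c}\phi_c=D(c),\qquad\int_\T\phi_c=1.
\]
It satisfies $\|\phi_c-1\|_{H^{5/4}}\lesssim\delta+|c|$. Let $\phi:=\phi_0$, $\mu:=D(0)$, $\varphi_j:=\phi(y_j)$ and $b_j':=b'(y_j)$. Then $\mu$ is real, $\phi(y+\pi)=\overline{\phi(y)}$ and $\int_\T b\phi=0$. For all $\Im c\ge0$,
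\begin{equation}\label{phi1}
\Big|\int_\T\chi q\phi^2d_c\Big|\lesssim\delta|c|,\qquad\alpha^2\int_\T\frac{\chi\phi^2}{b-i0}=i+O(\delta),\qquad\int_\T\frac{(1-\chi)\phi^2}b=O(\delta).
\end{equation}
If $\mu>0$, then $|D(c)|\gtrsim\mu+|c|$. Finally,
\begin{equation}\label{N}
N:=-2\sigma|b_1'|\,|\varphi_1|^2\Im(\varphi_1^2)=\pi^2\sigma^2(1+O(\delta)).
\end{equation}
\end{lemma}

\begin{proof}
The equation is $-\phi_c''+V_c\phi_c=D(c)$, where $V_c=(q-\alpha^2c)/(b-c)$ has norm $O(\delta+|c|)$ in $H^{-3/4}$. We invert $\p_y^2$ on functions of mean zero. The Neumann series converges in $H^1$ and in $H^{5/4}$, and $D(c)=\int_\T V_c\phi_c$. By \eqref{dc}, $\|\phi_c-\phi\|_{H^1}\lesssim\delta|c|^{1/2}+|c|$. The symmetry follows from $V_0(y+\pi)=\overline{V_0(y)}$. Multiplying \eqref{phi} by $b$ and integrating gives $\int_\T b\phi=0$.

The last two claims in \eqref{phi1} hold because $\phi=1+O(\delta)$ in $H^1$, $\int_\T\chi/(b-i0)=i/|b_1'|$ and $\int_\T(1-\chi)/b=0$. By the Frobenius method, $\phi=f_1+f_2\log(b-i0)$ near $y_j$, with $f_1,f_2$ analytic and $f_2(y_j)=0$. So $\phi$ extends boundedly to a half disc of absolute radius on which $\Im b<0$. For $|c|\le c_0$ we move the contour into these half discs. On the new contour $|d_c|\lesssim|c|$, which proves the first claim. For $|c|\ge c_0$ it follows from \eqref{dc}.

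Combining these bounds,
\[
D(c)-\mu=\int_\T\Big(qd_c-\frac{\alpha^2c}{b-c}\Big)\phi_c\phi=-ic+O\big((\delta+|c|^{1/2})|c|\big).
\]
This gives the lower bound on $D$, since $|\mu-ic|\gtrsim\mu+|c|$ for $\Im c\ge0$. Lastly,
\[
\Im\phi''={\rm P.V.}\frac qb\,\Im\phi+\frac{\pi\sigma\Re\varphi_1}{|b_1'|}(\delta_{y_1}-\delta_{y_2}),
\]
where $\delta_{y_j}$ is the Dirac mass with respect to $dy$. Up to a relative error $O(\delta)$ in $H^1$, $\Im\phi$ is therefore the triangle wave of mean zero with slopes $\pm\pi\sigma/2$. Thus $\Im\varphi_1=-\frac{\pi^2}4\sigma(1+O(\delta))$, which gives \eqref{N}.
\end{proof}

\section{The commutator estimate and spectral stability}\label{s3}

\subsection{The commutator estimate}
Define
\begin{gather*}
\|f\|_Y^2:=\sum_{k\ne0}\Big(|k|^{1/3}\|\Lambda^{-2/3}(Bf_k)\|^2+\|\Lambda^{-3/2}f_k\|^2\Big),\qquad\|f\|_Z^2:=\sum_k\|f_k\|_{L^\infty}^2,\\
\|f\|_*:=\|f\|_{H^{3/4}}+\|f\|_{H^2(\{|B|<1/2\})}.
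\end{gather*}
For $k\ne0$ we have $\|f_k\|_{L^\infty}^2\lesssim|k|^{-1}\|\Lambda f_k\|^2$. Commuting $B$ with $\Lambda^{-2}$ gives
\begin{equation}\label{Y0}
\sum_{k\ne0}|k|\big(\|\Lambda(B\psi_k)\|^2+\|\Lambda^{-1}(B\omega_k)\|^2\big)\lesssim\|\omega\|_Y^2.
\end{equation}
We will use the resulting bounds
\begin{equation}\label{Z}
\|u\|_Z\lesssim\|\omega\|,\qquad\|Bu^y\|_Z\lesssim\|\omega\|_Y,\qquad\sup_k\|(fg)_k\|\le\|f\|_Z\|g\|.
\end{equation}

Let $\cX:=\{r\in L^2:r_{\pm1,0}=0\}$. Let $\rho$ be the multiplier equal to $1$ for $k=0$, to $0$ at $(k,n)=(\pm1,0)$, and to $1-\Lambda^{-2}$ otherwise. On $\cX$ we have $1/3\le\rho\le1$.

\begin{proposition}\label{comm}
There is a self-adjoint operator $\cM$ on $\cX$, which preserves real functions, acts separately on each mode $k$ and vanishes for $k=0$, such that
\begin{equation}\label{pos}
|\Re\langle\cL r,\rho r\rangle|\lesssim\delta\|r\|_Y^2,\qquad\Re\langle\cL r,\cM r\rangle\gtrsim\|r\|_Y^2\qquad\text{for }r\in\cX.
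\end{equation}
On the mode $k$ we have $k\cM=m_kB+\mathcal E_k$. Here $m_k$ is a multiplier with $|m_k(n)|\lesssim1$ and $|m_k(n+1)-m_k(n)|\lesssim\Lambda^{-1}$, and $\mathcal E_k$ is tridiagonal in $n$ with entries $O(\Lambda^{-1})$.
\end{proposition}

The proof is in section \ref{s8}. For $S\in[1,\infty]$ put $\Gamma:=(1+\Lambda^2/S^2)^{-1}$ and $\cM_S:=\Gamma\cM\Gamma$. The form of $\cM$ implies, uniformly in $S$,
\begin{gather}
\|\cM_Sr\|\lesssim\|r\|,\qquad\|\Lambda\cM_Sr\|\lesssim\|\Lambda r\|,\qquad\|\p_x\cM r\|\lesssim\|Br_{\ne}\|+\|\Lambda^{-1}r_{\ne}\|,\label{M1}\\
|\langle vg,\p_y\cM_Sr\rangle|\lesssim\|g\|\big(\|Bv\|_Z\|\Lambda\Gamma r\|+\|v\|_Z\|r_{\ne}\|\big),\label{M2}\\
|\langle f,\rho r\rangle|+|\langle f,\cM_Sr\rangle|\lesssim\|f\|_*\|r\|_Y\qquad\text{if }f=f_{\ne}.\label{M3}
\end{gather}
For \eqref{M2}, note that $k\p_y\cM_S-B\p_y\Gamma^2m_k$ is bounded on $L^2$. Then use \eqref{Z} and $\sum k^{-2}<\infty$. For \eqref{M3}, write $f=Bf_1+f_2$ with $f_1\in H^{3/4}$ and $f_2\in H^2$, and use $\|\Lambda^{-3/4}\cM_Sr\|\lesssim\|r\|_Y$.

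We take $\theta$ so small that $\rho+\theta\cM_S\ge1/4$ on $\cX$ and $\Re\langle\Lambda r,\Lambda(\rho+\theta\cM_S)r\rangle\ge\|\Lambda r\|^2/4$.

\subsection{Proof of Theorem \ref{thm}(i)}
By conjugation it suffices to consider $k\ge1$ and $\Im c\ge0$. Let $\psi\ne0$ be the stream function of an eigenfunction, or of a generalized one. If $k=1$ and $|c|\le c_0$, then $\psi''=V_c\psi$. By Lemma \ref{Lphi}, $\psi$ is a multiple of $\phi_c$ and $D(c)=0$, which is impossible.

In the other cases we use functions $\omega^\eta\in L^2$, $\eta\to0+$, such that
\[
(L_k-c^\eta)\omega^\eta=f^\eta,\qquad\Im c^\eta\ge0,\qquad c^\eta\to c,\qquad\Delta^{-1}\omega^\eta\to\psi\ \text{ in }H^1,
\]
and $f^\eta\to0$ in $H^1$ and, near $\pm\pi/2$, in $H^2$. For an eigenfunction, take the function itself. For a generalized one, take $c^\eta=c+i\eta$ and $\omega^\eta=b''\psi/(b-c^\eta)$, so that $f^\eta=b''(\psi-\Delta^{-1}\omega^\eta)$.

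Write $\omega^\eta=\kappa+r$, where $\kappa=\int_\T\omega^\eta$ if $k=1$ and $\kappa=0$ otherwise. Note that $L_11=q/\alpha^2$. We multiply the equation by $ik$, pair it with $(\rho+\theta\cM)r$ and take real parts. The term with $c^\eta$ has a good sign. By \eqref{pos} and the proof of \eqref{M3}, $\|r\|_Y\lesssim\delta|\kappa|+o(1)$. If $k=1$, integrating the equation gives $c_0|\kappa|\lesssim\|r\|_Y+o(1)$. Hence $\|\omega^\eta\|_Y\to0$, which contradicts $\psi\ne0$. \qed

\section{The approximate solution and bounds on the remainder}\label{s4}

In sections \ref{s4}--\ref{s6} we assume that $|\sigma|\ge\sigma_0$ and that $a:=(\mu/N)^{1/2}$ is small depending on $\sigma_0$. Thus $a^2\lesssim_{\sigma_0}\mu\le a^2$. We set $T:=1/\epsilon$ and assume
\begin{equation}\label{par}
S_0:=a^{-100},\qquad T\ge4S_0,\qquad0\le\nu T^3\le a^{100}.
\end{equation}
Fix an odd real $F_0\in C_c^\infty(\R)$ with $F_0(t)=t$ on $[0,50]$. Define
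\begin{equation}\label{Phi}
F(t):=T^{-2}F_0(t/T),\qquad\Phi(z):=-\frac{\mu a|b_1'|}{\Re\varphi_1}\int_\R F_0(s)\sin(sz)\,ds.
\end{equation}
Let $\omega$ be the global smooth solution with datum \eqref{data}. Then $\|\oin\|\lesssim a^3T^{-3/2}$ and $A(0)=0$. The equation and the datum are invariant under $\omega(x,y)\mapsto-\omega(-x,y+\pi)$, so $A$ is real.

\subsection{The time scale}
Let $S$ be a non-increasing $C^1$ function on an interval $[0,t_1]$, $t_1\le50T$, with
\begin{equation}\label{S}
S(0)=T,\qquad S\ge S_0,\qquad|\dot S|\lesssim1,\qquad S(s)\ge\tfrac1{200}\big(S(t)+t-s\big)\quad\text{for }s\le t.
\end{equation}
It is chosen in section \ref{s6}. For a function with values in a normed space $X$, put
\[
[f]_X:=\sup_{t\le t_1}S(t)^{3/2}\|f\|_{L^2(0,t;X)}.
\]
We omit $X$ when it is $\mathbb C$ or $L^2$. The set where $S$ lies between $R$ and $2R$ has length $O(R)$. Summing over dyadic $R$, we get for $\lambda>-1$
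\begin{equation}\label{dy}
[S^{-2}]\lesssim1,\qquad\int_0^tS^{-\lambda}|f|\,ds\lesssim_\lambda[f]\,S(t)^{-\lambda-1},\qquad\|f\|_{L^2(0,t-\tau)}\lesssim[f]\,(S(t)+\tau)^{-3/2}.
\end{equation}

\subsection{The approximate solution}
Define
\[
J(t,p):=\int_0^te^{-i\tau p}A(t-\tau)\,d\tau,\qquad J':=\p_pJ=-i\int_0^t\tau e^{-i\tau p}A(t-\tau)\,d\tau.
\]
Let $J^\flat$ be the last integral restricted to $\tau\le S(t)/a$. The linear response to $A$ is
\[
\Omega_1:=w-\int_\T w+i\alpha^2A,\qquad w:=i\alpha^2A\phi+\chi q\phi\,J(t,b)-iA\frac{(1-\chi)q\phi}b.
\]
Set $E:=\chi q\phi\,\big(J(t,b)+iA/(b-i0)\big)$. By \eqref{phi}, $w=-iA(\phi''-\alpha^2\phi)-i\mu A+E$. Hence
\begin{equation}\label{Psi}
\Omega_1-w=i\mu A-\int_\T E,\qquad\Delta^{-1}\Omega_1=-iA\phi+\Psi,\qquad\Psi:=\Delta^{-1}\Big(E-\int_\T E\Big).
\end{equation}
The quadratic response $W$ solves $(\p_t+b\p_x)W=-Q$ with $W(0)=0$, where
\[
Q:=4A\sum_{j=1}^2q(y_j)\,b_j'\,\chi_j\Re(\varphi_je^{ix})\Re\big(\varphi_je^{ix}J^\flat(t,b)\big).
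\]
It has only the modes $0,\pm2$. We put
\[
\Omega:=2\Re(\Omega_1e^{ix})+W,\qquad r:=\omega-\Omega\in\cX,\qquad v:=u^y-2A\Re(\phi e^{ix}),
\]
and we measure the errors by
\[
\Xi:=\Xi_0+[r]_Y+\nu^{1/2}[\nabla r]+[\dot A]+[E]_{H^{-5/4}},\qquad\Xi_0:=\sup_{t\le t_1}S^{3/2}\|r\|.
\]
Until the end of section \ref{s5} we assume \eqref{S} and
\begin{equation}\label{boot}
[A]\le2a,\qquad\Xi\le a^2.
\end{equation}

By Plancherel's theorem and \eqref{dy}, with norms taken in $p\in\R$,
\begin{equation}\label{J}
\begin{gathered}
\|J\|\lesssim aS^{-3/2},\qquad\|J\|_{L^\infty}\lesssim aS^{-1},\qquad\|J'\|+\|J^\flat\|\lesssim aS^{-1/2},\\
\|\p_pJ^\flat\|\lesssim a^{1/2}S^{1/2},\qquad\|J'-J^\flat\|+\big\||p|^{1/2}J'\big\|\lesssim a^{3/2}S^{-1/2}.
\end{gathered}
\end{equation}
For the last term, integrate by parts in $\tau$ to get $\|pJ'\|\lesssim a^2S^{-1/2}$, and interpolate. Also $A(t)^2\le2\|A\|_{L^2(0,t)}\|\dot A\|_{L^2(0,t)}$. Using Duhamel's formula for $W$, we obtain
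\begin{equation}\label{Om}
\begin{gathered}
|A|+\|\Omega\|+\|\omega\|\lesssim aS^{-3/2},\qquad\|\p_yW\|\lesssim a^{3/2}S^{-1/2},\qquad\|\p_y\Omega\|\lesssim aS^{-1/2},\\
\|\p_y\Omega_1-\chi q\phi b'J'(t,b)\|\lesssim S^{-1},\qquad\|\p_y\Omega\|_{L^2(y\notin\operatorname{supp}\chi)}\lesssim S^{-3/2}.
\end{gathered}
\end{equation}

Near $y_j$, the mode $W_2$ is a multiple of $\chi_j\mathcal W(t,b)$, where
\begin{equation}\label{W2}
\mathcal W(t,p):=\int_0^te^{-2i(t-s)p}A(s)J^\flat(s,p)\,ds=\int_0^\infty e^{-i\xi p}\,\widetilde{\mathcal W}(t,\xi)\,d\xi.
\end{equation}
By the Cauchy-Schwarz inequality, $|\widetilde{\mathcal W}|\le\xi\|A\|^2_{L^2(0,t)}\lesssim\xi S^{-3}$. We use this for $\xi\le S$, and $\|\mathcal W\|\lesssim S^{-3/2}$ for $\xi\ge S$. This gives $\|W\|_Y\lesssim S^{-13/6}$. With \eqref{Z}, \eqref{par} and \eqref{Psi}, we conclude that
\begin{equation}\label{v}
[W]_Y+\nu^{1/2}[\nabla\Omega]\lesssim a^{10},\qquad[Bv]_Z\lesssim\Xi+a^{10},\qquad[Bu^y]_Z\lesssim a,\qquad\|u\|_Z+\|v\|_Z\lesssim S^{-3/2}.
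\end{equation}

\subsection{Bounds on the remainder}

\begin{proposition}\label{rem}
We have $\Xi\lesssim[E]_{H^{-5/4}}+a^{5/2}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the residual.} Since $\p_tJ+ipJ=A$,
\[
(\p_t+ib)w=b''A\phi+i\dot A\Big(\alpha^2-\frac{(1-\chi)q}b\Big)\phi.
\]
Therefore, up to terms in the modes $(\pm1,0)$,
\begin{equation}\label{req}
\p_tr+\cL r+u\cdot\nabla r-\nu\Delta r=\nu\Delta\Omega-f^{(1)}-f^{(2)}.
\end{equation}
Here $f^{(1)}:=2\Re(\mathcal Re^{ix})-b''\p_x\Delta^{-1}W_{\ne}$ and $f^{(2)}:=u\cdot\nabla\Omega-Q$, with
\[
\mathcal R:=i\dot A\Big(\alpha^2(\phi-1)-\frac{(1-\chi)q\phi}b\Big)+ib(\Omega_1-w)-ib''\Psi.
\]
Since $E$ is supported in $\operatorname{supp}\chi$, we have $\|\Psi\|_*\lesssim\|E\|_{H^{-5/4}}$. Also $\|\phi-1\|_*\lesssim\delta$. So \eqref{Psi} and \eqref{v} give
\begin{equation}\label{f1}
[f^{(1)}]_*\lesssim\delta\Xi+[E]_{H^{-5/4}}+a^3.
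\end{equation}
Next we write
\[
f^{(2)}=u^x\p_x\Omega+v\p_y\Omega+\big(2A\Re(\phi e^{ix})\p_y\Omega-Q\big).
\]
Near $y_j$ we have $|\phi-\varphi_j|\lesssim|b|^{1/2}$. By \eqref{J}, \eqref{Om} and \eqref{v},
\[
\|f^{(2)}\|\lesssim S^{-3}+aS^{-1/2}\|Bv\|_Z+a^{3/2}S^{-1/2}|A|,\qquad\text{so}\qquad\int_0^t\|f^{(2)}\|\,ds\lesssim a^{5/2}S(t)^{-3/2}.
\]

\textbf{Step 2: the energy estimate.} We pair \eqref{req} with $(\rho+\theta\cM_{S(t)})r$. The operator norms of $\p_t\Gamma$, $[\Gamma,b]$ and $[\Gamma,b'']$ are $O(S^{-1})$, and $\|(1-\Gamma)r\|_Y^2\lesssim S^{-1}\|r\|^2$. The factor $k$ in $\cL$ is cancelled by the factor $1/k$ in $\cM$. Thus \eqref{pos}, applied to $\Gamma r$, gives
\[
\langle\cL r,\cM_Sr\rangle\ge C^{-1}\|r\|_Y^2-CS^{-1}\|r\|^2.
\]
For the transport term we use $\langle u\cdot\nabla r,r\rangle=0$, the Sobolev inequality, \eqref{M1} and \eqref{M2}:
\begin{align*}
|\langle u\cdot\nabla r,\rho r\rangle|&\le\|u\|_{L^4}\|r\|\,\|\nabla\Lambda^{-2}r_{\ne}\|_{L^4}\lesssim\|\omega\|\,\|r\|^2,\\
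|\langle u^xr,\p_x\cM_Sr\rangle|&\le\|u\|_{L^6}\|r\|\,\|\p_x\cM_Sr\|_{L^3}\lesssim S^{1/3}\|\omega\|\,\|r\|^2,\\
|\langle u^yr,\p_y\cM_Sr\rangle|&\lesssim\big(S\|Bu^y\|_Z+\|\omega\|\big)\|r\|^2.
\end{align*}
Here $S^{1/3}\|\omega\|\lesssim aS^{-1}$. By \eqref{dy} and \eqref{v},
\[
\int_0^tS^{-1}\|r\|^2\,ds\lesssim\Xi_0^2\,S(t)^{-3},\qquad\int_0^tS\|Bu^y\|_Z\|r\|^2\,ds\lesssim a\,\Xi_0^2\,S(t)^{-3}.
\]
We integrate in time and use \eqref{M3} for $f^{(1)}$. The result is
\[
\Xi_0^2+\theta[r]_Y^2+\nu[\nabla r]^2\lesssim a^6+(\theta+a)\Xi_0^2+\delta[r]_Y^2+[f^{(1)}]_*[r]_Y+a^{5/2}\Xi_0.
\]
We fix $\theta$ small and then take $\delta\ll\theta$. It follows that $\Xi_0+[r]_Y+\nu^{1/2}[\nabla r]\lesssim[f^{(1)}]_*+a^{5/2}$.

Finally, \eqref{Adot}, \eqref{Psi} and $\int_\T b\phi=0$ give $[\dot A]\lesssim[E]_{H^{-5/4}}+[r]_Y+a^{10}$. We insert \eqref{f1} and absorb $\delta\Xi$.
\end{proof}

\section{The amplitude equation}\label{s5}

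By the Paley-Wiener theorem, a multiplier $m(c)$ between Hilbert spaces which is holomorphic and bounded in $\Im c>0$ defines a causal operator. Its norm on each $L^2(0,t)$, and hence for $[\,\cdot\,]$, is at most $\sup\|m\|$. Also, by \eqref{dy} and the Cauchy-Schwarz inequality,
\begin{equation}\label{tri}
|\cK[f_1,f_2,f_3](t)|\lesssim[f_2][f_3]\int_0^\infty\frac{\tau^2|f_1(t-\tau)|}{(S(t)+\tau)^3}\,d\tau\lesssim[f_1][f_2][f_3]\,S(t)^{-2}.
\end{equation}

\begin{proposition}\label{amp}
There is a holomorphic multiplier $\mathcal G$ on $\Im c>0$, with $|\mathcal G|\lesssim1$ and $|\mathcal G-1|\lesssim|c|/\mu$, such that $U:=A/a$ satisfies
\[
\big[U-\mathcal G(F+\cK[U])\big]\lesssim_{\sigma_0}a^{1/2}.
\]
Moreover $\Xi\lesssim_{\sigma_0}a^{5/2}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: an exact identity.} The first mode solves $(\p_t+iL_1)\omega_1=\cN$, where
\[
\cN:=-\p_yG-i(u^x\omega)_1-\nu\alpha^2\omega_1,\qquad G:=(u^y\omega)_1-\nu\p_y\omega_1.
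\]
The functions $A,E,r_1,\cN$ do not depend on $S$. They are defined for all $t\ge0$ and, by the enstrophy inequality, have Laplace transforms for large $\Im c$.

Let $\zeta:=(1-\chi)\phi/b$, which is smooth, and let $\xi_c:=\chi\phi/(b-c)+\zeta$. Equation \eqref{phi} gives, for any function $\psi$ of $y$,
\[
\int_\T\big((b-c)(\psi''-\alpha^2\psi)-b''\psi\big)\xi_c=-\mu\int_\T\psi-\ell_c(\psi),
\]
where
\[
\ell_c(\psi):=\int_\T\chi q\phi\psi\,d_c-\alpha^2c\int_\T\frac{\chi\phi\psi}{b-c}+c\int_\T\psi\,(\zeta''-\alpha^2\zeta).
\]
By \eqref{dc}, $|\ell_c(\psi)|\lesssim(|c|^{1/2}+|c|)(\|B\psi\|_{H^1}+\|\psi\|)$. We have $\widehat E=-i\widehat A\,\chi q\phi\,d_c$. So \eqref{Psi} gives
\[
\widehat\psi_1=-i\widehat A\,(\phi+\widetilde\phi_c)+\Delta^{-1}\widehat r_1,\qquad\|\widetilde\phi_c\|_{H^1}\lesssim\delta\min\{|c|,1\}^{1/2},
\]
with $\widetilde\phi_c$ holomorphic in $c$. Testing the transformed equation against $\xi_c$, we obtain
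\begin{equation}\label{id}
D_*(c)\widehat A=\widehat\cF-i\ell_c(\Delta^{-1}\widehat r_1)+\alpha^2c\widehat A\int_\T\chi\phi^2d_c,
\end{equation}
where
\begin{align*}
D_*(c)&:=\mu+\ell_c(\phi+\widetilde\phi_c)+\alpha^2c\int_\T\chi\phi^2d_c,\\
\cF(t)&:=-i\int_\T\chi\phi e^{-itb}\oin_1-i\int_0^t\!\!\int_\T\chi\phi e^{-i(t-s)b}\cN(s)\,ds-\int_\T\zeta\,\cN(t).
\end{align*}
By \eqref{phi1} and $\|\phi'\|\lesssim\delta$, we have $D_*=\mu-ic+O(\delta|c|)$ on the whole upper half plane. So $|D_*|\gtrsim\mu+|c|$, and we set $\mathcal G:=\mu/D_*$. Note that $-ic\widehat A$ is the transform of $\dot A$, and that $\|\widehat E\|_{H^{-5/4}}\lesssim\delta\min\{|c|,1\}^{3/4}|\widehat A|$. Hence \eqref{id} implies
\begin{equation}\label{AE}
[A-D_*^{-1}\cF]\lesssim\mu^{-1/2}\Xi,\qquad[E]_{H^{-5/4}}\lesssim\delta\big(\mu^{-1/4}[\cF]+\Xi\big).
\end{equation}

\textbf{Step 2: the small terms of $\cF$.} We claim that
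\begin{equation}\label{Fc}
\big[\cF-\mu aF-N\cK[A]\big]\lesssim a^{7/2}+a\Xi.
\end{equation}
In the first term of $\cF$ we pass to the variable $p$ and freeze $\chi\phi/|b'|$ at $y_1$ and $y_2$. By \eqref{Phi} and Fourier inversion the result is $\mu aF$. The error is $O(T^{-2})$ in $L^2(\R)$, hence $O(a^{10})$ in $[\,\cdot\,]$.

For the other terms we use that, by Minkowski's inequality and Plancherel's theorem,
\begin{equation}\label{Pl}
\Big\|\int_0^t(t-s)^m\int_\R e^{-i(t-s)p}g(s,p)\,dp\,ds\Big\|_{L^2(0,t')}\lesssim\int_0^{t'}S(s)^m\|g(s)\|\,ds,\qquad m\in\{0,1\}.
\end{equation}
From \eqref{Z}, \eqref{par} and \eqref{v},
\[
\|(u\omega)_1\|+\nu\|\omega\|\lesssim S^{-3},\qquad[S^{3/2}\nu\nabla\omega]\lesssim a^{10},\qquad[S^{3/2}BG]\lesssim1.
\]
So $\int_\T\zeta\cN$ is $O(a^{10})$ in $[\,\cdot\,]$. By \eqref{Pl} with $m=0$, so is the contribution of $\cN+\p_yG$. In the term with $\p_yG$ we integrate by parts. When the derivative falls on $\chi\phi$, the result is bounded pointwise by $C\int_0^t\|BG\|\,ds\lesssim S^{-5/2}$, which is again $O(a^{10})$ in $[\,\cdot\,]$. There remains
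\begin{equation}\label{mainF}
-\int_0^t(t-s)\int_\T\chi\phi b'e^{-i(t-s)b}G(s)\,ds,
\end{equation}
with
\[
G=A\phi\,(W_0+r_0)+A\overline\phi\,(W_2+r_2)+(v\omega)_1-\nu\p_y\omega_1.
\]
By \eqref{Pl} with $m=1$, the terms without $W$ contribute $O(a\Xi+a^{10})$.

\textbf{Step 3: the cubic term.} In the terms with $W$ we replace $J^\flat$ by $J'$. We then pass to the variable $p$ near each $y_j$, replace $\phi$ by $\varphi_j$, and remove the cutoffs. By the last bound in \eqref{J}, together with \eqref{dy} and \eqref{Pl}, the error is $O(a^{7/2})$.

Let $\tau=t-s>0$. The function $J'$, and the function \eqref{W2} with $J'$ in place of $J^\flat$, are superpositions of $e^{-i\xi p}$ with $\xi\ge0$. Their integrals against $e^{-i\tau p}$ vanish. So $W_2$ does not contribute. The mode $W_0$ has become
\[
-q(y_j)\,b_j'\,|\varphi_j|^2\int_0^sA(s')\big(J'+\overline{J'}\big)(s',p)\,ds',
\]
and $\frac1{2\pi}\int_\R e^{-i\tau p}\,\overline{J'(s',p)}\,dp=i\tau A(s'-\tau)$. Hence \eqref{mainF} reduces to
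\[
\sum_{j=1}^2i\,q(y_j)\,|b_j'|\,|\varphi_j|^2\varphi_j^2\,\cK[A]=N\cK[A],
\]
because $q(y_1)=-q(y_2)=\sigma$ and $\varphi_2=\overline{\varphi_1}$. This proves \eqref{Fc}.

\textbf{Step 4: conclusion.} By \eqref{boot}, \eqref{tri} and \eqref{Fc}, $[\cF]\lesssim a^3$. Proposition \ref{rem} and \eqref{AE} then give $\Xi\lesssim\delta\Xi+\mu^{-1/4}a^3+a^{5/2}$. Thus $\Xi\lesssim_{\sigma_0}a^{5/2}$. We insert this in \eqref{AE} and \eqref{Fc}, and use $Na^3=\mu a$, to get
\[
\big[A-a\,\mathcal G(F+\cK[U])\big]\lesssim_{\sigma_0}\mu^{-1/2}a^{5/2}+\mu^{-1}a^{7/2}\lesssim_{\sigma_0}a^{3/2}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem (I): the transition}\label{s6}

We split $U=P+e$, where $e$ solves the Volterra equation
\[
e=U-F-\cK[U]+\cK[e],\qquad t\ge0.
\]
It has a unique local $C^1$ solution, with $e(0)=0$. The solution continues as long as its $L^2$ norm stays finite, since this norm bounds $\cK[e]$ pointwise and $\dot e$ solves a linear Volterra equation. We have
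\begin{equation}\label{P}
P=F+\cK[P]+R,\qquad R:=\cK[P+e]-\cK[P]-\cK[e].
\end{equation}
The point of this splitting is that each of the six terms of $R$ contains both $P$ and $e$. Define
\[
S(t):=\Big(T^{-3}+\int_0^tP^2\,ds\Big)^{-1/3},\qquad\text{so that}\qquad\dot S=-\tfrac13S^4P^2,\qquad[P]\le1.
\]
Let $[0,t_1]\subset[0,50T]$ be the largest interval on which $S\ge S_0$ and
\begin{equation}\label{B}
\dot P\ge0,\qquad[e]\le a^{1/4},\qquad\Xi\le a^2,\qquad S(s)\ge\tfrac1{200}\big(S(t)+t-s\big)\quad\text{for }s\le t.
\end{equation}
Since $P(0)=0$ and $\dot P(0)=T^{-3}$, we have $t_1>0$. The bounds \eqref{dy} and \eqref{tri} do not use $|\dot S|\lesssim1$. They give
\begin{equation}\label{PR}
0\le P\lesssim S^{-2},\qquad|R|\lesssim a^{1/4}S^{-2}.
\end{equation}
Hence $|\dot S|\lesssim1$. So \eqref{S} and \eqref{boot} hold, and Proposition \ref{amp} improves the bound on $\Xi$. We now improve the other bounds in \eqref{B}.

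\textbf{Step 1: derivatives.} Let $\cK'$ be \eqref{K} with $2\tau$ in place of $\tau^2$, and let
\[
\mathcal B:=\int_0^\infty\tau^2f_1(t-\tau)f_2(t-\tau)f_3(t-2\tau)\,d\tau.
\]
The derivative of $\cK[f_1,f_2,f_3]$ can be placed on any one factor:
\begin{equation}\label{dK}
\p_t\cK=\cK[\dot f_1,f_2,f_3]+\mathcal B=\cK'-\mathcal B+\cK[f_1,\dot f_2,f_3]=\cK'-\cK[f_1,f_2,\dot f_3].
\end{equation}
Suppose that one factor is $P$ and that the other two satisfy $[f_i]\le1$. We use the formula which differentiates $P$. As in \eqref{tri}, $|\cK'|\lesssim S^{-3}$. By \eqref{PR}, $P(t-\tau)\lesssim(S(t)+\tau)^{-2}$. So $|\mathcal B|\lesssim S^{-3}$ when $f_1$ or $f_2$ is $P$.

In the remaining term, fix the argument $t-\eta$ of $\dot P$. Then $\tau\le\eta$, and one of the other two factors is evaluated before time $t-\eta/2$. By the Cauchy-Schwarz inequality and $\dot P\ge0$, this term is bounded by a multiple of
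\[
S^{-3/2}\int_0^\infty\eta^{1/2}\dot P(t-\eta)\,d\eta=\tfrac12S^{-3/2}\int_0^\infty\eta^{-1/2}P(t-\eta)\,d\eta\lesssim S^{-3}.
\]
Therefore
\begin{equation}\label{dR}
|\dot R|\lesssim a^{1/4}S^{-3},\qquad\dot P\lesssim S^{-3}.
\end{equation}

\textbf{Step 2: the bound on $e$.} We have $F+\cK[U]=P+\cK[e]$. By Proposition \ref{amp}, \eqref{tri} and \eqref{dR},
\[
[e]\lesssim_{\sigma_0}a^{1/2}+[(\mathcal G-1)P]+[\mathcal G\cK[e]]\lesssim_{\sigma_0}a^{1/2}+(\mu S_0)^{-1}+a^{3/4}\lesssim_{\sigma_0}a^{1/2}.
\]

\textbf{Step 3: a universal lower bound.} Fix $t$ and let $M:=P(t)+|R(t)|$. Then $F(t)+\cK[P](t)\le M$. Since $P$ increases,
\[
\cK[P](t)\ge P(t-\eta)^3\int_0^{\eta/2}\tau^2(\eta-2\tau)\,d\tau=\frac{\eta^4}{96}P(t-\eta)^3.
\]
It follows that
\[
\int_0^tP^2\,ds\le\int_0^\infty\min\big\{M^2,(96M\eta^{-4})^{2/3}\big\}\,d\eta\le6M^{3/2}.
\]
If $t\ge T$, then $T^{-3}\le F(t)^{3/2}\le M^{3/2}$. If $S\le T/2$, then $T^{-3}\le S^{-3}/8$. In both cases $S^{-3}\le7M^{3/2}$. By \eqref{PR},
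\begin{equation}\label{low}
P\ge\tfrac14S^{-2}\quad\text{and}\quad\dot S\le-\tfrac1{48}\qquad\text{whenever }t\ge T\text{ or }S(t)\le T/2.
\end{equation}
In particular $t_1\le49T$. If $S(s)\le T/2$, then $S(s)\ge S(t)+(t-s)/48$ for $t\ge s$. Otherwise $S(t)+t-s\le50T\le100S(s)$. So the last bound in \eqref{B} holds with $100$ in place of $200$.

\textbf{Step 4: strict monotonicity.} We have $\dot P=T^{-3}+\p_t\cK[P]+\dot R$. By \eqref{dK},
\[
\p_t\cK[P]\ge\int_0^\infty\tau^2P(t-2\tau)^3\,d\tau=\tfrac18I,\qquad I:=\int_0^\infty\tau^2P(t-\tau)^3\,d\tau.
\]
If $S\ge T/25$, then $T^{-3}$ dominates $\dot R$. If $S\le T/25$, then $F\le\frac2{25}S^{-2}$, and \eqref{P} and \eqref{low} give $\cK[P]\ge S^{-2}/8$. On the other hand, \eqref{tri} and H\"older's inequality give $\cK[P]\lesssim I^{1/3}S^{-1}$. Thus $I\gtrsim S^{-3}$, which dominates $\dot R$. In both cases $\dot P>0$.

\textbf{Step 5: conclusion.} All bounds in \eqref{B} have been improved, and $t_1<50T$. Hence $S(t_1)=S_0$. Since $|\dot S|\lesssim1$, there is an interval of length $\gtrsim S_0$ on which $S_0\le S\le2S_0\le T/2$. On it $P\ge S_0^{-2}/16$, while $e$ has $L^2$ norm at most $a^{1/4}S_0^{-3/2}$. So at some time $t\le49T$,
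\[
\|u^y(t)\|\ge A(t)\ge aS_0^{-2}/32.
\]
This proves Theorem \ref{thm}(iii) with $c_*=a^{201}/32$, a choice which also ensures \eqref{par}. \qed

\section{Proof of the main theorem (II): stability below the threshold}\label{s7}

We use one qualitative consequence of \cite[Theorem 1.1]{BCJ}. Suppose that $b\in C^4$ has exactly two critical points, both non-degenerate, and satisfies Theorem \ref{thm}(i). Then for small $\nu>0$, solutions of the linearized equation with $H^3$ data of zero $x$-average decay exponentially in $L^\infty$. As noted in the second remark after that theorem, the condition on the period there serves only to ensure the spectral assumption.

Let $\varepsilon$ be small depending on $\mu$, and suppose that $\|\omega\|\le\varepsilon\nu^{1/2}$ on $[0,t_1]$. We switch off the nonlinear term for $t>t_1$, and keep the name $\omega$. By the result just quoted,
\[
\mathcal I:=\int_0^\infty\cD\,dt<\infty,\qquad\cD:=\nu\|\nabla\omega\|^2+\|\omega\|_Y^2.
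\]
In this section $r$ is the orthogonal projection of $\omega$ on $\cX$.

\textbf{Step 1: the energy estimate.} Interpolation between the two parts of $\cD$ gives
\begin{equation}\label{int}
\|\omega_{\ne}\|+\|u_{\ne}\|_{L^\infty}\lesssim\nu^{-3/10}\cD^{1/2},\qquad\|B\omega_{\ne}\|+\|\Lambda^{-1/2}\omega_{\ne}\|+\|u^y\|_Z\lesssim\nu^{-1/5}\cD^{1/2}.
\end{equation}
With \eqref{Z}, it follows that on $[0,t_1]$
\begin{equation}\label{nl}
\|(u\omega)_{\ne}\|\lesssim\varepsilon\nu^{1/5}\cD^{1/2},\qquad\|B(u^y\omega)_1\|\lesssim\varepsilon\nu^{1/2}\cD^{1/2}.
\end{equation}
We pair \eqref{NS} with $(\rho+\theta\cM)r$. Note that $\|\cL(\omega-r)\|_*\lesssim\delta|A|$. Since $\langle u\cdot\nabla\omega,\omega\rangle=0$, the nonlinear term is, up to sign,
\[
\langle u\omega,\nabla(\rho r-\omega)\rangle+\theta\langle u^x\omega,\p_x\cM r\rangle+\theta\langle u^y\omega,\p_y\cM r\rangle.
\]
The function $\rho r-\omega$ has no zero mode, and its gradient has norm $O(\|\Lambda^{-1}\omega_{\ne}\|)$. By \eqref{M1}, \eqref{M2}, \eqref{int} and \eqref{nl}, each of the three terms is $O(\varepsilon\cD)$. Hence
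\begin{equation}\label{en}
\sup_t\|r\|^2+\int_0^\infty\big(\nu\|\nabla r\|^2+\|r\|_Y^2\big)\,dt\lesssim\|\oin\|^2+\delta^2\int_0^\infty|A|^2\,dt+\varepsilon\mathcal I.
\end{equation}
By \eqref{Adot} and $\int_\T b=0$, we have $|\dot A|\lesssim\|r\|_Y+(\varepsilon+\nu)\cD^{1/2}$. Therefore
\begin{equation}\label{hi}
\int_{|c|\ge c_0}|\widehat A|^2\,dc\lesssim\|\oin\|^2+\int_0^\infty\|r\|_Y^2\,dt+(\varepsilon+\nu)\mathcal I.
\end{equation}

\textbf{Step 2: low time frequencies.} Let $c\in[-c_0,c_0]$. We have
\begin{equation}\label{OS}
(b-c)\widehat\omega_1+i\nu\widehat\omega_1''-b''\widehat\psi_1=-i\oin_1+i\nu\alpha^2\widehat\omega_1+i\widehat g,\qquad g:=\mathbf 1_{t\le t_1}\big(\p_y(u^y\omega)_1+i(u^x\omega)_1\big).
\end{equation}
The function $H(z):=i\int_0^\infty e^{-izt-t^3/3}dt$ solves $zH+iH''=1$. On $\R$ it satisfies $|H^{(m)}(z)|\lesssim_m(1+|z|)^{-1-m}$. Let $z_j$ be the solution of $b(z_j)=c$ near $y_j$, let $l_j:=(\nu b'(z_j)^2)^{1/3}$, and set
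\[
\Theta:=\sum_{j=1}^2\frac{\chi_j}{l_j}H\Big(\frac{b-c}{l_j}\Big)+\frac{1-\chi}{b-c}.
\]
Then
\[
(b-c)\Theta+i\nu\Theta''=1+O(\nu^{1/3}),\qquad|\Theta^{(m)}|\lesssim(\nu^{1/3}+|b-c|)^{-1-m}\quad\text{for }m\le1.
\]
The difference $\Theta-(b-c-i0)^{-1}$ is supported in $\operatorname{supp}\chi$. By Plancherel's theorem in $p$, it is $O(\nu^{1/6})$ in $H^{-1}$.

We integrate \eqref{OS} against $\phi_c\Theta$. By Lemma \ref{Lphi}, the left side becomes
\[
iD(c)\widehat A-i\nu\int_\T\phi_c'\big(\widehat\omega_1'\Theta-\widehat\omega_1\Theta'\big)+O\big(\nu^{1/3}\|\widehat\omega_1\|+\nu^{1/6}\|\widehat\omega_1\|_Y\big).
\]
By \eqref{int}, all terms but the first have norm $O(\nu^{1/30}\mathcal I^{1/2})$ in $L^2(dc)$. The same holds for the term $\nu\alpha^2\widehat\omega_1$ on the right.

We have $\|\phi_c\Theta\|\lesssim\nu^{-1/6}$. The $L^2$ norm of $(\phi_c\Theta)'$ is $O(\nu^{-1/2})$ on $\operatorname{supp}\chi$ and $O(1)$ elsewhere. So \eqref{nl} shows that $\widehat g$ contributes $O(\varepsilon\mathcal I^{1/2})$. Finally,
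\[
\phi_c\Theta=\sum_j\chi_j\phi_c(z_j)\frac{\mathbf 1_{|b-c|>\nu^{1/3}}}{b-c}+O\Big(|b-c|^{-1/2}+\frac{\nu^{1/3}}{\nu^{2/3}+|b-c|^2}\Big).
\]
By the $L^2$ bound for the truncated Hilbert transform and Schur's test, the datum contributes $O(\|\oin\|)$. Since $|D|\gtrsim\mu$,
\begin{equation}\label{lo}
\int_{|c|\le c_0}|\widehat A|^2\,dc\lesssim\mu^{-2}\big(\|\oin\|^2+(\varepsilon^2+\nu^{1/15})\mathcal I\big).
\end{equation}

\textbf{Step 3: conclusion.} We combine \eqref{en}, \eqref{hi} and \eqref{lo}. The term $\delta^2\int|A|^2$ appears with an absolute constant and is absorbed. For $\varepsilon$ and $\nu$ small depending on $\mu$, we obtain $\mathcal I\lesssim\mu^{-2}\|\oin\|^2$. The $L^2$ bounds on $A$ and $\dot A$ control $\sup|A|$, so $\sup_t\|\omega\|\lesssim\mu^{-1}\|\oin\|$. If $\varepsilon_0\ll\mu\varepsilon$, a continuity argument allows any $t_1$.

Since $\int_0^\infty\|\nabla\omega\|^2dt<\infty$, we have $\|\omega(t_n)\|\to0$ along a sequence $t_n\to\infty$. Restarting the estimate at $t_n$ gives $\|\omega(t)\|\to0$. This proves Theorem \ref{thm}(ii). \qed

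\section{Proof of Proposition \ref{comm}}\label{s8}

We work on one mode $k\ge1$, and define $\cM$ for $k<0$ by conjugation. Let $f=r_k$, $z=\rho f$ and $\beta=B^4h$. Then
\[
\cL f=ik\sin y\,z+ik\big(\beta f+\beta''\Lambda^{-2}f\big),
\]
and $\beta''$ is $B^2$ times a function of size $O(\delta)$ in every $C^m$.

\textbf{Step 1: the first bound.} With $\psi=-\Lambda^{-2}f$, a direct computation gives
\[
\Re\langle\cL f,\rho f\rangle=\Re\,ik\langle(\beta+\beta'')f,\psi\rangle=O\big(\delta k\,\|\Lambda^{-1}(Bf)\|\,\|\Lambda(B\psi)\|\big).
\]
By \eqref{Y0}, this proves the first bound in \eqref{pos}.

\textbf{Step 2: the Kolmogorov flow.} For a bounded odd function $g$, define
\[
(M_gz)_n:=\tfrac12\big(g(n+\tfrac12)z_{n+1}+g(n-\tfrac12)z_{n-1}\big).
\]
We have $(i\sin y\,z)_n=\frac12(z_{n-1}-z_{n+1})$ and $(Bz)_n=\frac12(z_{n-1}+z_{n+1})$. Summation by parts gives
\begin{equation}\label{vir}
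4\Re\langle i\sin y\,z,\rho M_gz\rangle=2\sum_n\rho_n\big(g(n+\tfrac12)-g(n-\tfrac12)\big)|(Bz)_n|^2+\sum_n\varpi_n|z_n|^2,
\end{equation}
where
\begin{align*}
\varpi_n&:=\tfrac12(\rho_{n+1}-\rho_{n-1})\big(3g(n-\tfrac12)-g(n-\tfrac32)\big)-\tfrac12\rho_{n+1}\,g^{[3]}_n,\\
g^{[3]}_n&:=g(n+\tfrac32)-3g(n+\tfrac12)+3g(n-\tfrac12)-g(n-\tfrac32).
\end{align*}
Here $\varpi_{-n}=\varpi_n$, and $g^{[3]}_n$ is an average of $g'''$ over $[n-\frac32,n+\frac32]$.

Take $g(\xi)=\arctan(\xi/L)$ with $L\ge L_0k$, where $L_0$ is a large absolute constant. With $X=\xi/L$,
\[
g'''(\xi)=L^{-3}\frac{6X^2-2}{(1+X^2)^3}.
\]
The first term of $\varpi_n$ is nonnegative for $n\ge0$. For $0\le n\le L/2$, the second term is $\gtrsim L^{-3}$. For $n\ge L/2$ we have $\rho_{n+1}-\rho_{n-1}=4n^{-3}(1+O(L_0^{-1}))$ and $4\arctan\frac12>1.8$, so the first term is at least $\frac32n^{-3}$. In this range the second term is at least $-n^{-3}$, because $3X^5(1+X^2)^{-3}\le0.8$. Hence $\varpi_n\gtrsim(L+|n|)^{-3}$ for all $n$.

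The identity \eqref{vir} is linear in $g$. We now choose
\[
g(\xi):=\sum_{j\ge0}2^{-j/3}\arctan\frac\xi{2^jL_0k},\qquad\cM:=k^{-1}\rho M_g\rho.
\]
Put $\gamma:=k^{1/3}\Lambda^{-4/3}\lesssim\Lambda^{-1}$. Then $|g|\lesssim1$, $g'\approx\gamma$, $|g''|\lesssim\gamma/\Lambda$ and $\varpi_n\gtrsim\Lambda^{-3}$. The second sum in \eqref{vir} controls $\|B(z-f)\|^2$. It also controls the term $n=0$, which is missing from the first sum when $k=1$. Therefore
\[
\Re\langle ik\sin y\,z,\cM f\rangle\gtrsim\|\gamma^{1/2}(Bf)\|^2+\|\Lambda^{-3/2}f\|^2=\|f\|_Y^2.
\]

\textbf{Step 3: the perturbation.} Let $s_{n+1/2}:=\rho_n\rho_{n+1}g(n+\frac12)$. Then $k\cM=m_kB+\mathcal E_k$, with
\[
m_k(n)=\tfrac12(s_{n+1/2}+s_{n-1/2}),\qquad(\mathcal E_kf)_n=\tfrac14(s_{n+1/2}-s_{n-1/2})(f_{n+1}-f_{n-1}).
\]
The first differences of $s$ are $O(\gamma)$ and its second differences are $O(\gamma/\Lambda)$. This gives the stated form of $\cM$. It also gives $\|\gamma^{-1/2}B\mathcal E_kf\|\lesssim\|f\|_Y$.

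Multiplication by a smooth function is bounded for the weights $\gamma^{\pm1/2}$, uniformly in $k$. The matrix entries of $[m_k,B^3h]$ are $O(\delta\gamma_n^{1/2}\gamma_l^{1/2}(1+|n-l|)^{-2})$. Hence
\begin{align*}
|\Im\langle\beta f,m_kBf\rangle|&=\tfrac12\big|\langle[m_k,B^3h]Bf,Bf\rangle\big|\lesssim\delta\|f\|_Y^2,\\
|\langle\beta f,\mathcal E_kf\rangle|&=|\langle B^2h\,Bf,B\mathcal E_kf\rangle|\lesssim\delta\|f\|_Y^2,\\
|\langle\beta''\psi,k\cM f\rangle|&\lesssim\delta\|\Lambda(B\psi)\|\,\|\Lambda^{-1}k\cM f\|\lesssim\delta\|f\|_Y^2.
\end{align*}
For small $\delta$ these terms are absorbed by Step 2. Summing over $k$ proves the second bound in \eqref{pos}. \qed

\end{document}
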